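\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\Op}{\operatorname{Op}^w_h}
\title[Restriction lower bounds on convex curves]{Uniform restriction lower bounds on convex curves in negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a hyperbolic counterpart of the Bourgain--Rudnick restriction lower bound. On a closed hyperbolic surface, the $L^2$ norms of all high-frequency eigenfunctions are uniformly bounded below on every smooth oval that does not bound an embedded round disc. On the excluded circles we obtain a polynomial bound. In variable negative curvature, the uniform bound holds whenever the billiard inside the oval has conjugate points. No subsequence is discarded, and no analyticity, genericity or size assumption is made.

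An eigenfunction with small trace is almost invariant under quantized reflections in the curve. We show that, after rescaling, compositions of these reflections approximate any finite family of Hamiltonian maps of the plane. We then construct a finite family whose small perturbations have no common almost invariant quantum state.
\end{abstract}
\maketitle

\section{Introduction and main results}

How small can a high-frequency eigenfunction be on a fixed curve? On the flat square torus, Bourgain and Rudnick proved a uniform $L^2$ lower bound on curves with nowhere vanishing curvature \cite{BR09}, and showed that only geodesics can be nodal at infinitely many eigenvalues \cite{BR11}. Toth and Zelditch asked whether this rigidity survives on other surfaces \cite{TZ21}. Wu and Xiao recently found Liouville tori on which it fails, and traced the failure to cancellation between two waves with the same tangential momentum \cite{WX26}. Their lower bounds apply when some wave has no such partner. In negative curvature every wave has a partner, because all directions carry mass \cite{DJ18,DJN22}. Can the partners cancel?

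We rule this out for convex closed curves, apart from an explicit exceptional class. The result concerns every eigenfunction of high frequency, and the curve may be arbitrarily small.

\subsection{Restriction to ovals}
Let $M=\Gamma\backslash X$ be a closed connected smooth surface of negative curvature, with universal cover $X$. An \emph{oval} is a smooth simple closed curve $\gamma\subset X$ of positive geodesic curvature. It bounds a convex domain $D$, with outward normal $\nu$, and its projection to $M$ need not be embedded. We lift to $X$ the eigenfunctions
\begin{equation}\label{eq:eigen}
 -h^2\Delta u=u,\qquad \norm u_{L^2(M)}=1.
\end{equation}

\begin{theorem}[Ovals on hyperbolic surfaces]\label{thm:hyperbolic}
Let $M$ be hyperbolic and let $\gamma=\partial D$ be an oval. There are $c,h_0>0$ such that every solution of \eqref{eq:eigen} with $h<h_0$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
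\item Unless $D$ is a round disc whose interior embeds in $M$,
\begin{equation}\label{eq:main}
 \norm u_{L^2(\gamma)}\ge c\qquad\text{and}\qquad
 \norm{h\partial_\nu u}_{L^2(\gamma)}\ge c.
\end{equation}
\item In the remaining case, $\norm u_{L^2(\gamma)}\ge ch^{45}$.
\end{enumerate}
\end{theorem}

The billiard in $D$ has \emph{conjugate points} if some nontrivial infinitesimal variation of a billiard trajectory fixes two of its reflection points. By a theorem of Bialy \cite[Theorem 1.1]{Bia13}, circles are the only ovals in the hyperbolic plane whose billiards have none. This is the source of the exception above.

\begin{theorem}[Variable curvature]\label{thm:variable}
Let $M$ have negative curvature, and let $\gamma$ be an oval whose billiard has conjugate points. Then \eqref{eq:main} holds for all sufficiently small $h$.
\end{theorem}

In particular, such an oval is nodal at only finitely many eigenvalues, even when the metric is merely smooth. The method does not reach open arcs or nonconvex curves, and the uniform bound on embedded round circles remains open. The constants are not effective.

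\subsection{Quantum maps without common invariant states}
The analytic ingredient is a statement about $L^2(\R)$. Let $\D_R\subset\R^2=T^*\R$ be the disc of radius $R$. A diffeomorphism of $\R^2$ is \emph{elementary} if it is a finite composition of time-one maps of bounded smooth Hamiltonian vector fields.

A \emph{quantization} of a symplectic map over a relatively compact set is an associated compactly microlocalized Fourier integral operator whose principal symbol has modulus at most one everywhere and exactly one over that set. A bounded family $f_h$ is $o(1)$ \emph{on} an open subset $O$ of phase space if $\norm{\Op(a)f_h}\to0$ for all $a\in C_c^\infty(O)$.

\begin{theorem}[A stable obstruction to invariance]\label{thm:gap}
There are $R,K,\varepsilon>0$ and a finite family $\mathcal F$ of elementary maps with the following property. For each $F\in\mathcal F$, let $F'$ be a smooth symplectic embedding defined near $\overline\D_R$ with $\norm{F'-F}_{C^K(\D_R)}<\varepsilon$, and let $U_{F'}$ quantize $F'$ over $\D_R$. If $f_h$ is bounded in $L^2(\R)$ along a sequence $h\to0$ and
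\[
 U_{F'}f_h=f_h+o(1)\quad\text{on }F'(\D_R)\qquad(F\in\mathcal F),
\]
then $f_h=o(1)$ on $\D_1$.
\end{theorem}

All these maps preserve area, so invariance of the defect measure cannot give this conclusion. The proof uses the phases of wave packets.

\subsection{The dynamics of reflections}
Let $\A$ be the annulus of oriented geodesics of $X$ that meet the interior of $D$, with its natural area form. Let $B:\A\to\A$ be the billiard map. A \emph{word} is a finite composition, on its natural domain, of $B^{\pm1}$ and of the maps $g:\A\cap g^{-1}\A\to\A$ with $g\in\Gamma$.

Call $\gamma$ \emph{universal} if the following holds for all $R,K,\varepsilon>0$ and every finite family $\mathcal F$ of elementary maps. There are words $w_F$ and an embedding $\Psi$ of a large disc into $\A$, multiplying area by a constant, such that
\begin{equation}\label{eq:universal}
 \norm{\Psi^{-1}w_F\Psi-F}_{C^K(\D_R)}<\varepsilon\qquad(F\in\mathcal F).
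\end{equation}

\begin{theorem}[Conjugate points imply universality]\label{thm:universal}
Every oval whose billiard has conjugate points is universal.
\end{theorem}

\subsection{Related results and organization}
Dyatlov--Jin \cite{DJ18} and Dyatlov--Jin--Nonnenmacher \cite{DJN22} proved that every semiclassical measure on a closed negatively curved surface has support $S^*M$. We use this theorem. Galkowski--Zelditch \cite{GZ21} deduced lower bounds for the Dirichlet and Neumann data taken together, for which cancellation is not an issue. Quantum ergodic restriction \cite{TZ13,DZ13} treats the trace alone, along a subsequence of density one. For the full sequence, Jung \cite{Jun14} proved exponentially small lower bounds on geodesic circles. Ghosh--Reznikov--Sarnak \cite{GRS13} obtained bounds with an arbitrarily small power loss for Hecke--Maass forms on closed horocycles.

Several ideas in the proof have precedents elsewhere. Deriving a spectral gap from separation of long products follows the pattern of Bourgain--Gamburd \cite{BG08}, and cancellation between nearby branches goes back to Dolgopyat \cite{Dol98}. B\'ar\'any--Kolossv\'ary--Troscheit \cite{BKT25} used nonlinearity to separate compositions of interval maps in a stable way. Lemma~\ref{lem:husimi} adapts to Wigner functions the use of negative moments of the derivative by DeWitt--Dolgopyat \cite{DD25}. Universal dynamics near generic homoclinic tangencies was found by Gonchenko--Turaev--Shilnikov \cite{GTS07}. Here no perturbation is available, and Lazutkin's invariant circles \cite{Laz73} take the place of a parameter.

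Section~\ref{sec:reflection} reduces the restriction bound to Theorems~\ref{thm:gap} and \ref{thm:universal}. Sections~\ref{sec:jets} and \ref{sec:gap} prove the first of these, and Sections~\ref{sec:tangency} and \ref{sec:universal} prove the second. Section~\ref{sec:circles} treats round circles. Passing to a double cover, we assume that $M$ is oriented.

\section{A microlocal reflection law}\label{sec:reflection}

The tangential covectors at the entry and exit points give symplectomorphisms $\iota_-$ and $\iota_+$ from $\A$ to the open coball bundle $B^*\gamma$, and $B=\iota_-^{-1}\iota_+$. We identify $\A$ with $B^*\gamma$ by $\iota_-$. With $r=(1-\xi^2)^{1/2}$, define the outgoing and incoming data
\[
 f_\pm=\tfrac12\bigl(\Op(r^{1/2})u|_\gamma\pm\Op(r^{-1/2})hD_\nu u|_\gamma\bigr).
\]
The symbols are cut off outside a compact subset of $B^*\gamma$ containing all the points to be used.

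We recall two standard consequences of the microlocal normal form $hD_{x_1}$; see \cite[Chapter 12]{Zwo12} and \cite{SZ02,DZ13}. First, $f_\pm$ are bounded in $L^2(\gamma)$, and their defect measures are the outward and inward fluxes through $\gamma$ of the semiclassical measure of $u$. Second, if a compact family of geodesics crosses two curves transversally, then the data at the two crossings are related, up to $O(h)$, by a quantization of the Poincar\'e map.

\begin{proposition}[Restriction to a universal oval]\label{prop:restriction}
If $\gamma$ is universal, then \eqref{eq:main} holds for all sufficiently small $h$.
\end{proposition}

\begin{proof}
Suppose that one of the two norms in \eqref{eq:main} tends to zero along a sequence. Then $f_+=\pm f_-+o(1)$, with a fixed sign. Propagation across $D$ shows that $f_-$ is invariant, up to $o(1)$, under a quantization of $B$. Propagation between $\gamma$ and $g^{-1}\gamma$, together with $u\circ g=u$, gives the same conclusion for each $g\in\Gamma$. By composition it holds for every word, over any relatively compact part of its domain.

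Apply \eqref{eq:universal} to the data of Theorem~\ref{thm:gap}, with $R+1$ in place of $R$. If $\Psi$ multiplies area by $\beta$, conjugate by a quantization of the symplectic map $z\mapsto\Psi(\beta^{-1/2}z)$ and then by a unitary dilation, which replaces $h$ by $h/\beta$. This turns $f_-$ into a family satisfying the hypotheses of Theorem~\ref{thm:gap}. Hence $f_-=o(1)$ on $\Psi(\D_1)$, and a semiclassical measure of $u$ vanishes on a nonempty open subset of $S^*M$. This contradicts \cite{DJN22}.
\end{proof}

\section{Random maps with separated jets}\label{sec:jets}

In this section and the next, put
\begin{equation}\label{eq:constants}
 K=20000,\qquad \delta=\frac1{100K},\qquad d=\frac{20}\delta,\qquad
 \kappa=\frac\delta{1000},\qquad s=\frac\kappa2.
\end{equation}
We also fix a small neighborhood $\mathcal U$ of the identity in $SL_2(\R)$ and a small $\theta>0$. Both are absolute and are specified in the proof of Lemma~\ref{lem:husimi}. The parameter $\Lambda$ is then taken sufficiently large, and $R_0=\Lambda^6$, $R=5R_0$.

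\subsection{The generators}
The $K$-jet $J$ of an oriented curve consists of a point $z$, a unit tangent $e$, and the coefficients in the graph representation
\[
 x\longmapsto z+xe+\sum_{k=2}^Kc_kx^k\,e^\perp.
\]
Set $N(J)=1+\max_k|c_k|^{1/(k-1)}$. The \emph{stretch} of a map $F$ at $J$ is $\sigma=|dF(z)e|$. We need three properties of the action on jets.

\begin{enumerate}[label=\textup{(J\arabic*)}]
\item Call $F$ \emph{close to the identity} at $z$ if $\norm{dF(z)-I}\le1/10$ and its derivatives of orders $2,\dots,K$ have norm at most one. Then $N(FJ)\le C_KN(J)$.
\item If $A$ is affine and area-preserving, then $N(AJ)\le1+C_K\norm{dA}\max(\sigma^{-2},\sigma^{-4})N(J)$.
\item If $F$ preserves area, then for fixed $(z,e)$ its action on $(c_2,\dots,c_K)$ is triangular, with diagonal entries $\sigma^{-k-1}$.
\end{enumerate}

For (J1), magnify by $N(J)$ and use compactness. In the frames adapted to $J$ and its image, $dF$ has the form $(x,y)\mapsto(\sigma x+\beta y,y/\sigma)$ with $|\beta|\le\norm{dF}$, which gives (J3). For (J2), the coefficient of order $k$ in $x+(\beta/\sigma)\sum c_jx^j$ is at most $N_1^{k-1}$, where $N_1=N(J)\norm{dA}/\sigma$. Inverting this series bounds the new $k$th coefficient by $C_K\sigma^{-k-1}N_1^{k-1}$.

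Given a finite list of maps $F'$, its \emph{alphabet} consists of these maps and their inverses, counted with multiplicity. The symbols $\Prob$ and $\E$ refer to independent uniform choices of letters.

\begin{lemma}[A stable alphabet]\label{lem:alphabet}
There is $N_0=N_0(K)$ such that, for large $\Lambda$, there are $\varepsilon>0$ and a finite list $\mathcal F_0$ of elementary maps with the following property. Replace each member by any symplectic $\varepsilon$-perturbation in $C^K(\D_R)$. For all $z\in\D_{4R_0}$ and all jets $J$ at $z$, the letters $F$ of the resulting alphabet satisfy:
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $|Fz-z|\le2\Lambda^5$ and $\norm{dF(z)}\le2\Lambda$;
\item $N(FJ)\le\Lambda^6N(J)$, and $N(FJ)\le\max(N_0,\Lambda^{-1/2}N(J))$ if $\sigma\ge\Lambda^{0.9}$;
\item $\Prob(\sigma<\Lambda^{0.9})\le\Lambda^{-0.05}$;
\item if $N(J)\le N_0+1$, then $\Prob\bigl(N(FJ)\le N_0+1,\ \sigma\le2\Lambda^{-0.9}\bigr)\le\Lambda^{-K^2/3}$;
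\item the matrix $dF(F^{-1}z)$ lies in one of finitely many disjoint sets $\mathcal Q_j\subset A_j\mathcal U$, and it lies in $\mathcal Q_j$ with probability at most $p_j$. Here $\mathcal Q_j,A_j,p_j$ are independent of $z$, and
\[
 \sum_jp_j\bigl(|A_j^Te|^{-s}+|A_j^Te|^{s-2}\bigr)\le\theta\qquad(|e|=1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A continuous model.} Choose a unit vector $e_0$ and a phase $\varphi$ uniformly and independently, and set
\[
 H(z)=z+\Lambda^5\sin\bigl(\Lambda^{-4}\langle z,e_0\rangle+\varphi\bigr)e_0^\perp.
\]
Let $G$ be the time-one map of a Hamiltonian chosen uniformly from a small $L^2$ ball of real trigonometric polynomials of degree at most $K+1$ in each variable. The radius of the ball depends only on $K$ and makes $G$ close to the identity everywhere. Put $F=G_1HG_2$, where $G_1,G_2$ are independent copies of $G$. The law of $F$ is invariant under inversion and under conjugation by translations.

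Property (A1) is clear. Near any point, $H$ is its affine approximation followed by a map close to the identity. By (J1) and (J2), we have $N(FJ)\le C_K\Lambda^5N(J)$ in general, and $N(FJ)\le C_K(1+\Lambda^{-0.8}N(J))$ if $\sigma\ge\Lambda^{0.9}$. This gives (A2) with $N_0=2C_K$. We choose $C_K$ to allow one further factor close to the identity, so that (A2) also covers small perturbations.

At a given point, $dH$ has the law of $I+\Lambda\cos\varphi\;e_0^\perp\otimes e_0$. For a unit vector $e$,
\[
 |dH\,e|\ge\Lambda|\cos\varphi|\,|\langle e,e_0\rangle|-1,\qquad \E|dH\,e|^{-2}=1.
\]
The second identity holds because $|Ae|^{-2}$ has mean one on the unit circle for every $A\in SL_2(\R)$. The first bounds the probability in (A3) by $C\Lambda^{-0.1}\log\Lambda$. Together they show, by uniform integrability, that $\E(\sigma^{-s}+\sigma^{s-2})\to0$ as $\Lambda\to\infty$.

The law of $A=dF(F^{-1}z)$ is independent of $z$, and $|A^Te|=|dF^{-1}(z)e^\perp|$. Partition a neighborhood of the support of this law into small sets $\mathcal Q_j$ with null boundaries, and take $p_j$ slightly larger than their probabilities. This proves (A5).

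Hamiltonian vector fields act transitively on jets of curves, and our trigonometric polynomials realize every $(K+1)$-jet of a function at every point. If the ball is small enough, the map from the Hamiltonian to $G_2J$ is therefore a submersion, uniformly for $N(J)\le N_0+1$. Thus $G_2J$ has density at most $C_K$ in the variables $(z,e,c_2,\dots,c_K)$, and its base point ranges over a set of bounded area. Condition on $G_1H$ and apply (J3) in each fiber. The probability in (A4) is at most
\[
 C_K\prod_{k=2}^K\Lambda^{-0.9(k+1)}\le C_K\Lambda^{-0.45K^2}.
\]

\emph{Discretization.} The estimates above have room to spare, and they remain true if the thresholds defining the events are relaxed slightly. In (A3)--(A5) the relevant points and jets range over compact sets. These properties therefore persist when the law of $F$ is replaced by a sufficiently good weak approximation with finitely many equally weighted atoms, and when the atoms are perturbed slightly in $C^K(\D_R)$. Symmetry of the law accounts for the inverses.
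\end{proof}

\subsection{Separation of long products}
Fix a perturbed alphabet of smooth maps as in the lemma. Constants may now depend on it, and $h$ is small. A \emph{string} is a sequence of
\[
 n=\left\lfloor\frac{\delta\log(1/h)}{\log(2\Lambda)}\right\rfloor
\]
letters. We also write $b=F_n\cdots F_1$ for the corresponding map. The string is \emph{admissible} at $z_0$ if the successive images of $z_0$ stay in $\D_{3R_0+1}$. In that case the orbit of the disc of radius $h^{2\delta}$ about $z_0$ stays in $\D_{4R_0}$. Induction with the chain rule gives
\begin{equation}\label{eq:derivatives}
 \norm{db}\le h^{-\delta},\qquad \norm{d^kb}\le C_kh^{-k\delta}
\end{equation}
on this disc. The same bounds hold along the orbit for partial products and their inverses.

\begin{lemma}[Separation]\label{lem:separation}
The strings admissible at $z_0$ can be divided into regular and irregular ones so that the irregular strings have probability at most $h^\kappa$ and, for each regular $b$,
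\[
 \Prob\Bigl(b'\text{ is regular and }\max_{0\le k\le K}\norm{d^k(b-b')(z_0)}\le h^{1/2}\Bigr)\le h^{20}.
\]
\end{lemma}

\begin{proof}
Let $J_0$ be the jet of the horizontal line at $z_0$, and let $J_j=F_jJ_{j-1}$. A step is \emph{bad} if its stretch is less than $\Lambda^{0.9}$, and a string is \emph{regular} if it has at most $n/30$ bad steps. By (A3), the irregular strings have probability at most $2^n\Lambda^{-n/600}\le h^\kappa$.

By (A2), a bad step increases $\log_\Lambda\max(1,N(J_j)/N_0)$ by at most $6$. Any other step decreases it by at least $1/2$ or brings it to zero. Consequently, a regular string has at least $n-13n/30>n/2$ steps for which
\begin{equation}\label{eq:goodstep}
 N(J_{j-1})\le N_0,\qquad N(J_j)\le N_0,\qquad \sigma\ge\Lambda^{0.9}.
\end{equation}

Fix $b$. For a random string $b'=F'_n\cdots F'_1$, run the backward chain
\[
 \widetilde J_n=bJ_0,\qquad \widetilde J_{j-1}=(F'_j)^{-1}\widetilde J_j,
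\]
stopping if it leaves $\D_{4R_0}$. Its initial state is fixed, and its letters are again independent and uniform.

Suppose that $b'$ belongs to the event in the lemma, and let $J'_j$ be its forward chain. By \eqref{eq:derivatives}, the derivatives up to order $K$ of the parametrized curves defining $\widetilde J_j$ and $J'_j$ differ by $O(h^{1/2-(2K+1)\delta})$. These curves have speed at least $h^\delta/2$. Shrinking the parameter by $h^{3\delta}$ and magnifying the plane by at most $Ch^{-4\delta}$ gives curves with speed comparable to one and bounded derivatives. Their graph coefficients are Lipschitz functions of those derivatives. Undoing the scaling, we find that $\widetilde J_j$ and $J'_j$ differ by $O(h^{1/2-7K\delta})=o(1)$.

By \eqref{eq:goodstep}, the backward chain thus takes at least $n/2$ steps of the kind described in (A4). The probability of this is at most
\[
 2^n\Lambda^{-K^2n/6}\le(2\Lambda)^{-K^2n/8}\le Ch^{K/800}\le h^{20}.\qedhere
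\]
\end{proof}

\section{Absence of invariant states}\label{sec:gap}

We prove Theorem~\ref{thm:gap}. Cover $\D_{3R_0}$ by an absolute number of discs of radius $R_0/2$. Let $\mathcal F$ consist of $\mathcal F_0$ and the translations taking these discs to $\D_{R_0/2}$. The alphabet is formed from the perturbations of $\mathcal F_0$ alone, and an inverse letter is quantized by the adjoint operator.

\subsection{Reduction to an eigenvector}
Suppose that a subsequence of $f_h$ has a defect measure $m$ with $m(\D_1)>0$. By Egorov's theorem, $m$ is invariant under the perturbed maps. The translations give $m(\D_{3R_0})\le Cm(\D_{R_0})$ with an absolute constant.

Choose $\chi\in C_c^\infty(\D_{3R_0};[0,1])$ equal to one on $\D_{2R_0}$, and define the compact self-adjoint operator
\[
 P=\E\,P_F,\qquad P_F=\Op(\chi)U_F\Op(\chi).
\]
Choose $\chi_0\in C_c^\infty(\D_{2R_0};[0,1])$ equal to one on $\D_{R_0}$, with gradient $O(1/R_0)$, and put $g_h=\Op(\chi_0)f_h$. Then
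\[
 \norm{g_h}^2-\langle Pg_h,g_h\rangle\longrightarrow
 \frac12\,\E\int(\chi_0-\chi_0\circ F)^2dm
 \le C\Lambda^{-2}\int\chi_0^2\,dm.
\]
For small $h$ in the subsequence, there is therefore a vector $v$ with
\begin{equation}\label{eq:eigenvector}
 Pv=\tau v,\qquad \norm v=1,\qquad \tau\ge\tfrac12.
\end{equation}
It is microlocalized in $\operatorname{supp}\chi$. We will show that it can be neither concentrated nor spread out in phase space.

\subsection{Wave packets}
Let $\omega$ be the area form and $T_z$ the Weyl translations, so that $T_zT_{z'}=e^{i\omega(z,z')/2h}T_{z+z'}$. Put
\[
 \phi_0(x)=(\pi h)^{-1/4}e^{-x^2/2h},\qquad
 \phi_{z,A}=T_z\widehat A\phi_0,\qquad \phi_z=\phi_{z,I},
\]
where the metaplectic operator $\widehat A$ is defined up to sign. The transform
\[
 v\longmapsto V(z)=(2\pi h)^{-1/2}\langle v,\phi_z\rangle
\]
is an isometry into $L^2(\R^2)$. Write $\psi=O_y(\epsilon)$ if $\norm\psi\le C\epsilon$ and the transform of $\psi$ has norm $O(h^{10})$ outside the disc of radius $h^{1/2-2\delta}$ about $y$. For such a vector,
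\begin{equation}\label{eq:local}
 h^{-1/2}|\langle v,\psi\rangle|\le C\epsilon\mathcal M(y)+Ch^9,\qquad
 \mathcal M(y)^2=h^{-1}\int_{|y'-y|\le h^{1/2-2\delta}}|V|^2dy'.
\end{equation}
Note that $\norm{\mathcal M}_2\le Ch^{-2\delta}$.

We use the standard propagation formula for Gaussian packets over a short logarithmic time; compare \cite{CR97}. Let $p$ be a polynomial in $x/\sqrt h$. By stationary phase, a quantization of $F$ takes $T_z\widehat A(p\phi_0)$ to a packet of the same form with center $Fz$ and matrix $dF(z)A$. The new polynomial has an expansion in powers of $h^{1/2}\norm A^3$, and its leading term is $p$ times the principal symbol and the action phase.

Let $U_b$ and $P_b$ be the products of the operators along a string. They have norm at most $2$, since each factor has norm at most $1+Ch$. Iterate the expansion and truncate it at a fixed high order. If $b$ is admissible at $z_0$ and $|z-z_0|\le h^{2\delta}$, this gives
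\begin{equation}\label{eq:packet}
\begin{aligned}
 U_b\phi_z&=a_b(z)e^{iS_b(z)/h}\phi_{bz,db(z)}+O_{bz}(h^{0.4}),\\
 P_b\phi_z&=\chi_b(z)U_b\phi_z+O_{bz}(h^{0.4}).
\end{aligned}
\end{equation}
Here $|a_b|=1$, $0\le\chi_b\le1$, both functions have gradient $O(h^{-\delta})$, and
\begin{equation}\label{eq:action}
 dS_b=\tfrac12\omega(b,db)-\tfrac12\omega(z,dz).
\end{equation}
The metaplectic sign is chosen continuously in $z$. If $b$ is not admissible, the packet meets a vanishing cutoff and $P_b\phi_z=O(h^{10})$. The same formulas apply to a single letter.

\subsection{Nonconcentration}
\begin{lemma}\label{lem:husimi}
The eigenvector \eqref{eq:eigenvector} satisfies $\norm V_4^4\le Ch^{-s}$.
\end{lemma}

\begin{proof}
Let $W$ be the Wigner function of $v$, and set
\[
 g_{t,A}(y)=\frac{e^{-|A^{-1}y|^2/t^2}}{\pi t^2},\qquad
 \rho_{t,A}=W*g_{t,A},\qquad E(t)=\norm{\rho_{t,I}}_2^2.
\]
Thus $\rho_{\sqrt h,A}(z)=(2\pi h)^{-1}|\langle v,\phi_{z,A}\rangle|^2$ and $E(\sqrt h)=\norm V_4^4$.

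We record two facts. By Moyal's identity, $\zeta\mapsto|\langle T_\zeta v,v\rangle|^2$ is its own semiclassical symplectic Fourier transform. Parseval's formula then gives
\begin{equation}\label{eq:purity}
 E(t)=ht^{-2}E(h/t).
\end{equation}
Also, if $\mathcal U$ is small enough, then
\begin{equation}\label{eq:domination}
 \rho_{\sqrt h,A'}\le C\rho_{\sqrt{2h},A}\qquad(A'\in A\,\mathcal U^2).
\end{equation}
By covariance, it suffices to check this at the origin with $A=I$. In the Hermite basis $(e_k)$,
\[
 2\pi h\,\rho_{\sqrt{2h},I}(0)=\tfrac23\sum_k3^{-k}|\langle v,e_k\rangle|^2.
\]
The Hermite coefficients of $\phi_{0,A'}$ are $O(2^{-k})$ for $A'$ near $I$, so Cauchy--Schwarz proves \eqref{eq:domination}. We also require the elements of $\mathcal U^2$ to have norm at most $2$.

Let $r$ maximize $t^{2s}E(t)$ over $t\ge\sqrt h$. Since $E(t)\le Ct^{-2}$ there, the lemma follows if $r$ stays bounded away from zero. Suppose instead that $r\to0$ along a subsequence.

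Equations \eqref{eq:eigenvector}--\eqref{eq:packet}, for a single letter, give
\[
 |V(y)|^2\le C\,\mathbf 1_{\D_{3R_0}}(y)\,\E\,\rho_{\sqrt h,dF(y)}(Fy)+o(1)_{L^2}.
\]
Here we used $h^{0.8}\norm{\mathcal M^2}_2\le Ch^{0.3-4\delta}$. Convolve with $g_{t,I}$, where $t^2=r^2-h$. The Gaussian tail beyond any fixed distance contributes $o(1)$ in $L^2$. If $dF(z)\in\mathcal Q_j$ and $y$ is sufficiently near $z$, then $dF(y)\in A_j\mathcal U^2$ and
\[
 g_{t,I}(z-y)\le4g_{2t,A_j}(Fz-Fy).
\]
By \eqref{eq:domination}, the letter $F$ therefore contributes at most $C\rho_{r',A_j}(Fz)$, where $r'^2=4t^2+2h\ge r^2$. Square, integrate, change variables from $z$ to $Fz$, and use (A5). With $d\mu=(2\pi)^{-2}|\widehat W|^2d\xi$, Plancherel's formula yields
\begin{equation}\label{eq:energy}
 E(r)\le C\int\sum_jp_je^{-r^2|A_j^T\xi|^2/2}\,d\mu(\xi)+o(1),
\end{equation}
where $C$ is absolute.

For $r|\xi|\asymp q$, (A5) bounds the integrand by $C\theta\min(q^{-s},q^{s-2})$. The choice of $r$, together with \eqref{eq:purity} when $r/q<\sqrt h$, gives
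\[
 \mu\{r|\xi|\le q\}\le2E(r/q)\le2\max(q^{2s},q^{2-2s})E(r).
\]
Summing over dyadic $q$ in \eqref{eq:energy}, we obtain $E(r)\le C\theta s^{-1}E(r)+o(1)$. Choose $\theta$ so that $C\theta/s\le1/2$. Then $E(r)\to0$. This is impossible, because $\rho_{r,I}$ has mass $1-o(1)$ in a fixed disc.
\end{proof}

\subsection{Cancellation among nearby products}
\begin{lemma}\label{lem:cancellation}
The eigenvector \eqref{eq:eigenvector} satisfies $\tau^n\norm V_1\le Ch^{\kappa/2}$.
\end{lemma}

\begin{proof}
Cover $\D_{3R_0}$ by a grid of squares $Q_0$ of side $h^{2\delta}$. Outside their union, $V$ is negligible. On each square, admissibility and regularity refer to its center. By \eqref{eq:derivatives}, all maps and phases below agree with their Taylor polynomials of degree $d$ up to $O(h^{10})$ in $C^K(Q_0)$. We may thus apply polynomial inequalities to them.

\emph{Grouping the strings.} Divide each square into $q^2$ equal squares, where $q=\lceil h^{-1/(40d)}\rceil$, and repeat for as long as the sides remain at least $h^{0.3}$. The last level is some $j_*\le12d$, and its squares have side at most $h^{0.29}$.

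Put $L=\lceil h^{-\kappa}\rceil$. A \emph{bundle} on a square $Q$ is a set of $L$ regular strings such that
\begin{equation}\label{eq:bundle}
 h^{0.6}\le\sup_Q|b-b'|\le h^{0.55}
\end{equation}
for any two of its members. Start with all regular strings on $Q_0$. At each square remove a maximal disjoint collection of bundles, and pass the remaining strings to each of its children.

We claim that the strings surviving along a chain $Q_0\supset\dots\supset Q_{j_*}$ have probability at most $h^7$. Call a set of strings \emph{small on $Q$} if its diameter in the supremum norm on $Q$ is at most $2h^{0.6}$. On $Q_{j_*}$, each string is within $h^{0.8}$ of its quadratic Taylor polynomial, which has twelve coefficients. Hence the survivors are covered by $h^{-12}$ sets that are small on $Q_{j_*}$.

A set of survivors that is small on $Q_{j+1}$ has diameter at most $Cq^dh^{0.6}\le h^{0.55}$ on $Q_j$. It contains no bundle on $Q_j$, so it is covered by $L$ sets that are small on $Q_j$. Going up the chain, we cover all survivors by $h^{-12}L^{j_*}\le h^{-13}$ sets that are small on $Q_0$. Within each of them, the $K$-jets at the center differ by $O(h^{0.6-2K\delta})\le h^{1/2}$. Lemma~\ref{lem:separation} proves the claim.

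\emph{Oscillation within a bundle.} Let $\mathcal B$ be a bundle on $Q$ and fix $b_0\in\mathcal B$. For $b\in\mathcal B$, \eqref{eq:bundle} gives $\norm{db-db_0}\le Ch^{0.25}$ on $Q$. Consequently,
\[
 \phi_{bz,db(z)}=\pm e^{i\omega(bz,b_0z)/2h}\phi_{b_0z,db_0(z)}+O_y(h^{0.04}),
\]
with a constant sign. For $y$ one may take the image of $z$ under any member of $\mathcal B$. By \eqref{eq:packet},
\begin{equation}\label{eq:average}
 \frac1L\sum_{b\in\mathcal B}P_b\phi_z=m_{\mathcal B}(z)\phi_{b_0z,db_0(z)}+O_y(h^{0.04}),\qquad
 m_{\mathcal B}=\frac1L\sum_{b\in\mathcal B}\pm a_b\chi_be^{i\Theta_b/h},
\end{equation}
where $\Theta_b=S_b+\frac12\omega(b,b_0)$. Equation \eqref{eq:action} gives $d\Theta_b-dS_{b_0}=\frac12\omega(b-b_0,db+db_0)$, and hence
\[
 d(\Theta_b-\Theta_{b'})=\omega(b-b',db_0)+O(h^{0.8}).
\]
For $b\ne b'$, this covector has norm at least $h^{0.6+\delta}/2$ somewhere on $Q$. After $Q$ is rescaled to the unit square, the polynomial approximating $(\Theta_b-\Theta_{b'})/h$ therefore has a nonconstant coefficient of size at least $h^{-0.09}$.

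We use van der Corput's estimate in the form of \cite[Proposition 2.1]{SW01}. If a real polynomial $p$ of degree at most $d$ has a nonconstant coefficient of size $\lambda$, then the integral of $e^{ip}$ over the unit square is $O_d(\lambda^{-1/d})$. Since the amplitudes vary by $O(h^\delta)$ on $Q$, we obtain
\begin{equation}\label{eq:oscillation}
 \frac1{|Q|}\int_Q|m_{\mathcal B}|^2\le\frac1L+Ch^{0.09/d}+Ch^\delta\le Ch^\kappa.
\end{equation}

\emph{Summation.} Define $\lambda_b(z)=|m_{\mathcal B}(z)|$ if $b$ was placed in a bundle $\mathcal B$ on a square containing $z$. Set $\lambda_b(z)=1$ for the other admissible strings and $\lambda_b(z)=0$ for the inadmissible ones. The claim above, Lemma~\ref{lem:separation} and \eqref{eq:oscillation} give $\E\norm{\lambda_b}_2^2\le Ch^\kappa$.

Let $V_b(z)=(2\pi h)^{-1/2}\langle v,U_b\phi_z\rangle$. This is the transform of $U_b^*v$, so $\norm{V_b}_2\le2$. In \eqref{eq:average}, the packet $\phi_{b_0z,db_0(z)}$ may be replaced by $U_b\phi_z$ for any $b\in\mathcal B$, up to a phase and the same error. Since $\tau^n\langle v,\phi_z\rangle=\E\langle v,P_b\phi_z\rangle$, estimate \eqref{eq:local} yields
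\[
 \tau^n|V(z)|\le\E\,\lambda_b(z)|V_b(z)|+Ch^{0.04}\,\E\,\mathcal M(bz)+Ch^9,
\]
where only admissible strings enter the expectations. Each $b$ is injective and preserves area. Integration and Cauchy--Schwarz give $\tau^n\norm V_1\le Ch^{\kappa/2}+Ch^{0.04-2\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
H\"older's inequality and Lemma~\ref{lem:husimi} give $\norm V_1\ge\norm V_4^{-2}\ge ch^{\kappa/4}$. Lemma~\ref{lem:cancellation} then implies $2^{-n}\le Ch^{\kappa/4}$. For large $\Lambda$, however, the definition of $n$ gives $2^{-n}\ge h^{\kappa/8}$. Thus \eqref{eq:eigenvector} is impossible for small $h$, and every defect measure of $f_h$ vanishes on $\D_1$.
\end{proof}

\section{Conjugate points and tangencies of invariant circles}\label{sec:tangency}

We use Lazutkin's theorem \cite{Laz73} in the following form, which holds for strictly convex billiards on Riemannian surfaces \cite[\S\S3 and 6]{PT16}. A subannulus of $\A$ has symplectic coordinates $(t,I)\in\T\times\mathcal I$, where $\T=\R/\mathbb Z$, in which
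\begin{equation}\label{eq:kam}
 B(t,I)=(t+\alpha(I),I)+\mathcal R(t,I),\qquad \alpha'\ne0.
\end{equation}
The remainder vanishes to infinite order on $\T\times\K$, where $\K\subset\mathcal I$ is compact and has positive measure. For $I\in\K$, the circle $\mathcal C_I=\T\times\{I\}$ is a smooth graph over $\gamma$.

Iterates of the integrable part have polynomially growing derivatives. Hence, for any fixed $a$,
\begin{equation}\label{eq:iterates}
 B^m(t,I)=(t+m\alpha(I),I)+O(\varrho^\infty)
 \quad\text{if }\operatorname{dist}(I,\K)\le\varrho,\ |m|\le\varrho^{-a},
\end{equation}
with all derivatives. A \emph{quadratic tangency} consists of a word $w$ and a point $z_0\in\T\times\K$ such that
\begin{equation}\label{eq:quadratic}
 w(z_0)\in\T\times\K,\qquad \partial_t(I\circ w)(z_0)=0,\qquad
 \partial_t^2(I\circ w)(z_0)\ne0.
\end{equation}

\begin{proposition}\label{prop:tangency}
If the billiard has conjugate points, then a quadratic tangency exists.
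\end{proposition}

Let $e_-$ and $e_+$ be the backward and forward endpoints of a geodesic on the circle $\partial X$. Their level sets are the unstable and stable leaves, respectively. These leaves are smooth curves with locally bounded curvature, and $(e_-,e_+)$ are $C^1$ coordinates \cite{HP75}.

Orient $\gamma$ and $\partial X$ counterclockwise, and let $x,x'$ be the arclength parameters of the entry and exit points. Rotating a chord about either end shows that
\begin{equation}\label{eq:positive}
 \partial_xe_\pm>0,\qquad \partial_{x'}e_\pm>0.
\end{equation}
Both $x$ and $x'$ increase along an invariant circle $\mathcal C_I$. It is therefore transverse to both foliations, and $e_\pm:\mathcal C_I\to\partial X$ are covering maps.

\subsection{Folds}
A \emph{fold} is a compact arc $t\mapsto w(t,I_0)$ along which $e_+$ is not monotone, where $w$ is a word and $I_0$ is a density point of $\K$.

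\begin{lemma}\label{lem:fold}
If the billiard has conjugate points, then a fold exists.
\end{lemma}

\begin{proof}
Variations of a trajectory $(x_j)$ solve a Jacobi equation
\[
 b_{j-1}y_{j-1}+a_jy_j+b_jy_{j+1}=0,\qquad b_j>0;
\]
see \cite[\S\S1--2]{Bia13}. The Wronskian $b_j(y_{j+1}\zeta_j-y_j\zeta_{j+1})$ of two solutions is constant. If they are independent, $y_j/\zeta_j$ is thus strictly monotone on any range where $\zeta_j>0$.

Take a trajectory on which $x_1$ and $x_N$ are conjugate, and let $\xi$ be the backward endpoint of its chord $(x_0,x_1)$. The leaf $\mathcal L=\{e_-=\xi\}$ is an arc joining the two ends of $\A$. Parametrize it by $x_1$ and put $y_j=dx_j/dx_1$. By \eqref{eq:positive}, $y_0<0<y_1$.

Where $\mathcal L$ meets an invariant circle, that circle supplies a positive solution. Hence $y_j>0$ there for every $j\ge1$. On the trajectory with conjugate points, $y_1,\dots,y_N$ cannot all be positive. Let $j\ge2$ be the least index for which $y_j$ vanishes somewhere on $\mathcal L$. At such a zero, $y_{j-1}>0$ and thus $y_{j+1}<0$. By \eqref{eq:positive}, the derivative of $e_+\circ B^j$ is negative at this point and positive on the invariant circle. So $e_+\circ B^j$ is not monotone on some compact subarc $\mathcal L_0$.

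Fix a density point $I_0$ and choose $g_k\in\Gamma$ with $g_kD\to\xi$. Lift the arc $e_+(\mathcal L_0)$ to $g_k\mathcal C_{I_0}$. The resulting geodesics pass through $g_kD$, so their backward endpoints tend uniformly to $\xi$. These arcs converge uniformly to $\mathcal L_0$, and $w=B^jg_k$ gives a fold for large $k$.
\end{proof}

The next lemma moves the tip of a fold onto an invariant circle. It is here that the positive measure of $\K$ is used.

\begin{lemma}[Matching two circles]\label{lem:matching}
Given a fold $w(\cdot,I_0)$, there are $g\in\Gamma$, a density point $I$ of $\K$, and $I'\in\K$ such that $gw(\cdot,I)$ is tangent to $\mathcal C_{I'}$ at a point near which the two curves do not coincide.

Suppose in addition that, in some smooth coordinates, the curvature of the fold everywhere exceeds the supremum of the curvatures of the stable leaves near it. Then the tangency may be taken quadratic.
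\end{lemma}

\begin{proof}
On some subarc, $e_+\circ w$ has an extremum $\xi$ that is not attained at the ends. Suppose that it is a maximum; the other case is symmetric. On a connected component of the maximum set, $\partial_t(e_+\circ w)=0$, and so $\partial_I(e_+\circ w)\ne0$. Restrict to a slightly larger interval $[t_1,t_2]$ whose endpoints are not maximum points. We may assume that on this interval $\partial_I(e_+\circ w)$ has a fixed sign and $e_-\circ w$ avoids $\xi$.

Follow a geodesic towards $\xi$ for times tending to infinity, and choose $g_k\in\Gamma$ taking its tangent vectors at those times into a compact set. After extraction they converge to a vector with backward endpoint $\eta$. The geodesic flow contracts horocyclic arcs of bounded length with bounded distortion, in the appropriate time direction. It follows that $g_k\to\eta$ in $C^1$ on compact subsets of $\partial X\setminus\{\xi\}$. It also follows that, for some $\varrho_k\to0$,
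\[
 |g_k^{-1}-\xi|\le C\varrho_k,\qquad (g_k^{-1})'\asymp\varrho_k
\]
on compact subsets of $\partial X\setminus\{\eta\}$.

Near a point of $\mathcal C_{I_0}$ where $e_-=\eta$, the curves $\mathcal C_{I'}$ are graphs $e_+=\psi(I',e_-)$. Here $I'$ ranges over a small interval $\mathcal I_0$ about $I_0$, the function $\psi$ is $C^1$, and $\partial_{I'}\psi\ne0$. Their preimages under $g_k$ contain the graphs of $\psi_k(I',e)=g_k^{-1}\psi(I',g_ke)$. Define
\[
 d_k(I,I')=\max_{t_1\le t\le t_2}\bigl[e_+w(t,I)-\psi_k(I',e_-w(t,I))\bigr].
\]
We have $d_k(I_0,I')=O(\varrho_k)$. The function $d_k$ is strictly monotone in $I$ with slopes comparable to $1$, and in $I'$ with slopes comparable to $\varrho_k$. Its zero set is thus a graph $I=\iota_k(I')$, where
\[
 |\iota_k-I_0|\le C\varrho_k,\qquad |\iota_k(I')-\iota_k(I'')|\asymp\varrho_k|I'-I''|.
\]
The set $\iota_k(\K\cap\mathcal I_0)$ has measure at least $c\varrho_k$. Since $I_0$ is a density point, this set meets $\K$ in positive measure for large $k$. It therefore contains a density point $I=\iota_k(I')$ with $I'\in\K$. The maximum defining $d_k(I,I')=0$ is not attained at $t_1$ or $t_2$, and the last maximum point is the required tangency.

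Finally, the circles are transverse to the unstable leaves. By the inclination lemma, the graphs of $\psi_k$ converge in $C^2$, in smooth coordinates, to the stable leaf $\{e_+=\xi\}$. Under the additional hypothesis, the two tangent curves have different curvatures for large $k$.
\end{proof}

\subsection{Making the tangency quadratic}
The first tangency obtained in this way may have infinite order. We use the twist of $B$ to sharpen it.

\begin{proof}[Proof of Proposition~\ref{prop:tangency}]
The two lemmas give a curve $w(\cdot,I_0)$ tangent to $\mathcal C_{I'}$, where $I_0$ is a density point and $I'\in\K$. Use the coordinates $t$ and $y=\alpha(I)-\alpha(I')$. After translating $t$, the curve is a graph $y=\Omega(t)$ with $\Omega(0)=\Omega'(0)=0$. The function $\Omega$ takes nonzero values arbitrarily near the origin, say on the right. Choose an integer $a$ such that the stable leaves near $\mathcal C_{I'}$ have $|dt/dy|<a/2$ and curvature less than $a$.

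For large $N$, let $t_N>0$ be the first point where $|\Omega'|=2/N$. Then $t_N\to0$. Suppose that $\Omega'(t_N)<0$; otherwise use negative iterates. For $N\le m\le2N$, \eqref{eq:iterates} shows that $B^m$ takes the graph over $[0,t_N]$ to
\[
 t\longmapsto\bigl(t+m\alpha(I')+m\Omega(t),\ \Omega(t)\bigr)+O(N^{-\infty}).
\]
The inverse slope of the main term is $m+1/\Omega'$. There is an interval $\Delta_m\subset[0,t_N]$ on which this quantity stays in $[-a,a]$ and passes from one endpoint to the other. The derivative of $e_+$ along the image has opposite signs at the two ends of $\Delta_m$, so the image is a fold. Its curvature is at least $cN^3|\Omega''|-O(N^{-\infty})$.

We claim that $|\Omega''|\ge N^{-2}$ throughout some $\Delta_m$. Otherwise, for each multiple $m$ of $4a$ in $[N,2N]$, choose a point of $\Delta_m$ where $|\Omega''|<N^{-2}$. The values of $\Omega'$ at these points are $cN^{-2}$-separated. There are at least $cN$ points, all in $[0,t_N]$, so two of them are at distance $o(1/N)$. By Taylor's formula their values of $\Omega'$ differ by $o(N^{-2})$, a contradiction.

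For large $N$ we have thus found a fold with curvature at least $cN>a$. The second part of Lemma~\ref{lem:matching} completes the proof.
\end{proof}

\section{Universal dynamics near a tangency}\label{sec:universal}

Theorem~\ref{thm:universal} follows from Proposition~\ref{prop:tangency} and the next statement.

\begin{proposition}\label{prop:universal}
An oval with a quadratic tangency is universal.
\end{proposition}

\begin{proof}
\emph{Rescaling.} Let $w$ and $z_0=(t_0,I_0)$ satisfy \eqref{eq:quadratic}. For each large integer $q$, choose $I_q=I_0+O(1/q)$ with $q\alpha(I_q)\in\mathbb Z$. The implicit function theorem gives $t_q=t_0+O(1/q)$ such that $\partial_t(I\circ w)=0$ at $(t_q,I_q)$. Write $(t'_q,I'_q)=w(t_q,I_q)$. Both $I_q$ and $I'_q$ are within $O(1/q)$ of $\K$.

There is an integer $m\in[q^2,q^4]$ with
\begin{equation}\label{eq:dirichlet}
 m\operatorname{dist}(m\alpha(I'_q),\mathbb Z)\le2.
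\end{equation}
Indeed, Dirichlet's theorem gives $m_0\le q^4$ with $\operatorname{dist}(m_0\alpha(I'_q),\mathbb Z)\le q^{-4}$, and we take the least multiple of $m_0$ that is at least $q^2$. Define the charts
\[
 \Phi_q(x,y)=(t_q+x/m,\ I_q+y/m^2),\qquad
 \Psi_q(x,y)=(t'_q+x/m,\ I'_q+y/m^2).
\]
Fix $\tau\in\R$ and choose integers $k$ with $kq/m\to\tau$. By Taylor's formula, \eqref{eq:iterates} and \eqref{eq:dirichlet}, the following limits hold in $C^\infty_{\mathrm{loc}}$, along a subsequence independent of $\tau$:
\begin{align*}
 \Psi_q^{-1}w\,\Phi_q&\longrightarrow(x/\beta,\ \beta y+c_0x^2),&&\beta c_0\ne0,\\
 \Phi_q^{-1}B^{kq}\Phi_q&\longrightarrow(x+\tau\alpha'(I_0)y,\ y),\\
 \Psi_q^{-1}B^m\Psi_q&\longrightarrow(x+a+by,\ y),&&b\ne0.
\end{align*}

Call a locally defined map \emph{attainable} if it is a $C^\infty_{\mathrm{loc}}$ limit of maps $\Psi_q^{-1}w_q\Psi_q$ along this subsequence, where the $w_q$ are words. Attainable maps are closed under composition, inversion and limits. Translate $y$ so as to remove $a$. The limits above show that the map $S$ and the whole Hamiltonian flow of $H$ are attainable, where
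\[
 S(x,y)=(x+by,y),\qquad H(x,y)=(y-y_0-cx^2)^2,\qquad bc\ne0.
\]

\emph{The generated Lie algebra.} Let $\mathfrak h$ consist of the smooth functions on $\{y>0\}$ whose local Hamiltonian flows are attainable. The product and commutator formulas for flows make $\mathfrak h$ a closed Lie algebra under the Poisson bracket. It contains $H\circ S^k$ for every $k\in\mathbb Z$. This is a polynomial in $k$, and its two highest coefficients give
\[
 y^4\in\mathfrak h,\qquad xy^3\in\mathfrak h.
\]
Repeated brackets produce $y^6,y^8,\dots$. By the Weierstrass theorem, $\mathfrak h$ contains every smooth function of $y>0$. It is therefore invariant under all the operators $G(y)\partial_x$.

For $1\le i\le4$, the polynomial $\partial_x^iH$ has degree $4-i$ in $x$ and a nonzero constant leading coefficient. It follows that $G(y)x^k\in\mathfrak h$ for all $G$ and $0\le k\le3$. The identity
\[
 \{x^3,G(y)x^k\}=\pm3G'(y)x^{k+2}
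\]
extends this to every $k$. Hence $\mathfrak h$ contains all smooth functions on the half-plane.

Now let $R$ and a finite family of elementary maps be given. Take a disc containing all the trajectories from $\overline\D_R$ that occur in their defining flows, and place it in the half-plane by a homothety. In this chart all the maps are attainable, which is \eqref{eq:universal}.
\end{proof}

Theorem~\ref{thm:variable} now follows from Theorem~\ref{thm:universal} and Proposition~\ref{prop:restriction}.

\section{Round circles}\label{sec:circles}

Let $M$ be hyperbolic. If $D$ is not round, Theorem~\ref{thm:hyperbolic} follows from Theorem~\ref{thm:variable} and Bialy's theorem. Suppose that $D$ is the disc of radius $r$ about a point $o$.

Describe a geodesic by its signed distance $p$ from $o$ and the angle $2\pi t$ of the perpendicular to it from $o$. Put $I=\sinh p$. The area form is a constant multiple of $dt\wedge dI$, and \eqref{eq:kam} holds on all of $\A$ with no remainder and with $\cos\pi\alpha=\tanh p/\tanh r$. If $g\ne1$ moves $o$ by a distance $\ell$, then, for a suitable origin of $t$,
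\begin{equation}\label{eq:circles}
 I\circ g=I\cosh\ell-\sqrt{1+I^2}\,\sinh\ell\cos2\pi t.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}\textup{(i)}]
If the interior of $D$ does not embed, some $g\ne1$ has $\ell<2r$. At $t=0$ and $I=\sinh(\ell/2)$, formula \eqref{eq:circles} gives a quadratic tangency. Propositions~\ref{prop:universal} and \ref{prop:restriction} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}\textup{(ii)}]
Separate variables about $o$. Let $hm$ range over a compact subinterval of $(0,\sinh r)$. The WKB expansion of the regular radial solution past its simple turning point \cite[Chapter 11]{Olv74} relates the Fourier coefficients of the trace and of the incoming data:
\[
 |\widehat{u|_\gamma}(m)|\ge\bigl(c\,|\sin(\pi\Phi_h(hm)/h)|-O(h^{50})\bigr)\,|\widehat{f_-}(m)|.
\]
Here $\Phi_h$ converges in $C^\infty$ to
\[
 \Phi_0(x)=\frac1\pi\int_{\operatorname{arsinh}x}^r\Bigl(1-\frac{x^2}{\sinh^2p}\Bigr)^{1/2}dp.
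\]
The derivative $\Phi_0'=-\alpha$ is not algebraic, so neither is $\Phi_0$. The ten analytic functions $x^i\Phi_0^j$ with $i+j\le3$ are therefore independent. Fix a sufficiently short interval $\mathcal I_1$ about a point where their Wronskian is nonzero.

Call $m$ \emph{exceptional} if $hm\in\mathcal I_1$ and $\Phi_h(hm)/h$ is within $h^{45}$ of an integer $n(m)$. We count these indices by the determinant method of Bombieri--Pila \cite{BP89}. Given ten of them, put $x_k=hm_k$, and let $\Delta$ be the integer determinant with entries $m_k^in(m_k)^j$. Then
\[
 h^{20}\Delta=\det\bigl(x_k^i\Phi_h(x_k)^j\bigr)+O(h^{46}).
\]
By the choice of $\mathcal I_1$, the determinant on the right has modulus comparable to $\prod_{k<l}|x_k-x_l|\ge h^{45}$. Thus $\Delta\ne0$, and this product of $45$ factors is at least $ch^{20}$. Any ten of the points $x_k$ therefore have diameter at least $ch^{4/9}$, and there are $O(h^{-4/9})$ exceptional indices.

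Suppose that $\norm u_{L^2(\gamma)}=o(h^{45})$ along a sequence. On $\{I\in\mathcal I_1\}$, the function $f_-$ is then a combination of exceptional modes, up to $o(1)$. By Poincar\'e recurrence, some $g\ne1$ maps a nonempty open subset $O$ of this annulus into the annulus. By \eqref{eq:circles}, we may shrink $O$ so that $\partial_t(I\circ g)\ne0$ on it.

Let $a\in C_c^\infty(gO)$, and let $U_g$ be the quantization of $g$ that preserves $f_-$. By stationary phase, the matrix entries of $\Op(a)U_g$ in the Fourier basis are $O(h^{1/2})$. Hence
\[
 \langle\Op(a)f_-,f_-\rangle=\langle\Op(a)U_gf_-,f_-\rangle+o(1)=O(h^{1/2-4/9})+o(1)\longrightarrow0.
\]
A semiclassical measure of $u$ thus vanishes on a nonempty open set, contrary to \cite{DJ18}.
\end{proof}

\end{document}
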